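\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\newtheorem*{main}{Main Theorem}
\newtheorem{theoint}{Theorem}
\renewcommand{\thetheoint}{\Alph{theoint}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\def\labelenumi{{\rm(\roman{enumi})}}

\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\QQ{{\overline{\mathbb{Q}}}}
\def\Zb{{\overline{\mathbb{Z}}}}
\def\Fb{{\overline{\mathbb{F}}}}
\def\La{\Lambda}
\def\GL{{\rm GL}}
\def\End{{\rm End}}
\def\cInd{\hbox{\rm c-Ind}}
\def\Gf{\mathsf{G}}
\def\Hh{\mathscr{H}}
\def\Ss{\mathscr{S}}
\def\Cc{\mathscr{C}}
\def\Aa{\mathscr{A}}
\def\Jj{\mathscr{J}}
\def\Oo{\mathcal{O}}
\def\Rr{\mathfrak{R}}
\def\Sym{\mathfrak{S}}
\def\fs{\mathfrak{s}}
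\def\ft{\mathfrak{t}}
\def\tr{\mathbf{t}}
\def\bc{\mathbf{c}}
\def\bl{{\boldsymbol{\lambda}}}
\def\bm{{\boldsymbol{\mu}}}
\def\g{\gamma}
\def\s{\sigma}
\def\e{\varepsilon}
\def\h{\varphi}
\def\la{\lambda}

\title[Reduction to the principal block for $\GL_m(D)$]
{Blocks of $\GL_m(D)$ over an integral domain:\\ reduction to the principal block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an inner form of a general linear group over a nonarchimedean local field of residual characteristic $p$, and let $R$ be an integral domain which is a $\Zb[1/p]$-algebra. For each block of smooth $R$-representations of $G$, we construct a compactly induced progenerator and identify its Hecke algebra. It follows that every block is equivalent to the principal block of a product of general linear groups over division algebras. There is no condition on $p$, on the level, or on the primes which fail to be invertible in $R$. We also obtain an integral, monoidal Jordan decomposition for finite general linear groups.
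\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The theory of types describes a block of smooth complex representations of a $p$-adic group as the category of modules over a Hecke algebra. For $G=\GL_m(D)$, where $D$ is a central division algebra over a nonarchimedean local field $F$, S\'echerre and Stevens~\cite{SS6} showed that this algebra is always a tensor product of affine Hecke algebras of type $A$; the case $D=F$ is due to Bushnell and Kutzko~\cite{BK}. Thus every complex block of $G$ is equivalent to the \emph{principal block}, the one containing the trivial character, of a product of general linear groups.

The same is expected for modular and integral coefficients (Dat~\cite{Da1}), although affine Hecke algebras no longer describe the blocks. Let $p$ be the residual characteristic of $F$ and $\ell\ne p$ a prime. The blocks of $G$ over $\Fb_\ell$ were determined in~\cite{SS16}, and Chinello~\cite{Ch} proved that each is equivalent to a level zero block. Over more general rings, the block decomposition is due to Helm--Kurinczuk--Skodlerack--Stevens~\cite{HKSS}, and Dat--Fintzen~\cite{DF} give a reduction to level zero for tame groups. The remaining step, from level zero to the principal block, has been carried out for $D=F$ over $\Zb_\ell$ (Dat~\cite{Da2}), and for the supercuspidal blocks of $G$ over $\Fb_\ell$ (Drevon--S\'echerre~\cite[Th\'eor\`eme~1.6]{DS}). In this paper we treat all blocks of all inner forms, over any integral domain which is a $\Zb[1/p]$-algebra.

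\medskip

Let $R$ be such a domain, and let $S$ be the set of primes invertible in $R$. Write $\Rr_R(G)$ for the category of smooth $R$-representations of $G$; a \emph{block} is an indecomposable direct factor of it. If $\varrho$ is a representation of a compact open subgroup $J$, put $\Hh(G,\varrho)=\End_G(\cInd_J^G\varrho)^{\rm op}$.

The algebras which replace the affine Hecke algebras are as follows. Let $k_D$ be the residue field of $D$. For a composition $\la$ of $r$, take the Gelfand--Graev representation of the Levi subgroup of type $\la$ in $\GL_r(k_D)$ and induce it parabolically. Let $\Gamma_\la$ be the summand given by the Lusztig series of semisimple elements whose order has no prime factor in $S$. Inflating to $\GL_r(\Oo_D)$, we set
$$
\Ss_R(r,D)=\Hh\Big(\GL_r(D),\ \bigoplus_\la\Gamma_\la\Big).
$$
Generators for this algebra are given in Lemmas~\ref{lem:fingen} and~\ref{lem:affgen}.

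\begin{main}
The category $\Rr_R(G)$ is a product of blocks. For each block $\mathfrak B$, there are a compact open subgroup $J$ of $G$ and a smooth representation $\varrho$ of $J$, free of finite rank over $R$, such that $\cInd_J^G\varrho$ is a progenerator of $\mathfrak B$ and
$$
\Hh(G,\varrho)\cong\bigotimes_{i=1}^l\Ss_R(r_i,D_i),
$$
for some positive integers $r_i$ and central division algebras $D_i$ over finite extensions of $F$. Moreover, $\mathfrak B$ is $R$-linearly equivalent to the principal block of $\Rr_R\big(\prod_{i=1}^l\GL_{r_i}(D_i)\big)$.
\end{main}

When $R=\CC$, the summand $\Gamma_{(1,\dots,1)}$ gives a Morita equivalence of $\Ss_\CC(r,D)$ with the affine Hecke algebra $\Hh(r,|k_D|)$, so the description of the blocks in~\cite{SS6} is a special case. (It is also an input, through~\cite{Ch}. Note that our $\varrho$ is usually reducible.) To our knowledge, the theorem is new for $D\ne F$ already over $\Fb_\ell$ and $\Zb_\ell$. Over rings such as $\Zb[1/pN]$, for general $N$, it is new even for $D=F$. The $D_i$ cannot in general be taken commutative (Remark~\ref{rem:division}). We do not study compatibility with parabolic induction or with the Langlands correspondence.

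\medskip

The proof has three steps. In each, $S$ is an arbitrary set of primes containing $p$ and the coefficient ring is $\La=\Zb[1/S]$. The first step concerns a finite field $k$. The Green parameter of a cuspidal representation of $\GL_n(k)$ has an $S$-primary part, whose Frobenius orbit we call its \emph{colour}.

\begin{theoint}\label{thm:A}
Let $c$ be a colour of cardinality $f$, and let $k'/k$ be an extension of degree $f$. For all $n$, the summand of trivial colour of $\La[\GL_n(k')]$ is Morita equivalent to the summand of colour $c$ of $\La[\GL_{fn}(k)]$. Together, these equivalences are monoidal for Harish-Chandra induction.
\end{theoint}

Over $\Zb_\ell$, the individual equivalences are due to Bonnaf\'e and Rouquier~\cite{BR}, and Dat~\cite{Da2} glues them over the building using the geometry of Deligne--Lusztig varieties. We proceed differently. We write down one equivalence over $\QQ$, made canonical by Whittaker vectors, and check on generators that it is integral. The theorem of Bonnaf\'e and Rouquier is needed only to compare two commutative rings. This is why we can treat all primes at once, and can follow the action of a uniformizer of $D$ on $k_D$.

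\begin{theoint}\label{thm:B}
The level zero part of $\Rr_\La(G)$ is a product of categories, each equivalent to the category of modules over an explicit tensor product $\bigotimes_i\Ss_\La(r_i,D_i)$.
\end{theoint}

Here the index $i$ runs through certain colours $c_i$. Suppose that $D$ has reduced degree $d$, that $c_i$ has cardinality $f_i$, and that $c_i$ has $g_i$ conjugates under ${\rm Gal}(k_D/k_F)$. Then $D_i$ has reduced degree $d/g_i$ over the unramified extension of $F$ of degree $f_ig_i$, and $\sum_ir_if_i=m$.

\begin{theoint}\label{thm:C}
The category $\Rr_\La(G)$ is a product of categories, each equivalent to the level zero part of $\Rr_\La(B^\times)$, for a product $B^\times$ of general linear groups over division algebras.
\end{theoint}

Theorem~\ref{thm:C} is essentially Chinello's, and is attributed to him in~\cite{HKSS}. Since~\cite{Ch} is written over fields, we include an argument showing that his isomorphism becomes integral after an unramified twist.

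Several other ideas are borrowed. Working with algebras with many objects follows~\cite{Da2}. Induced Gelfand--Graev representations are standard projective objects in this subject (see~\cite{BDK,He}), and our morphisms $\Delta,\nabla$ imitate the split and merge generators of Schur algebras, which Vign\'eras~\cite{Vi2} brought into the $p$-adic theory. Our crossing $\s$ is the braiding of Joyal and Street~\cite{JS}, normalized by Whittaker vectors in the manner of Shahidi.

\medskip

Section~\ref{S.not} fixes notation. Section~\ref{S.GG} studies morphisms between induced Gelfand--Graev representations, and section~\ref{S.Jordan} proves Theorem~\ref{thm:A}. Section~\ref{S.zero} contains the comparison of Hecke algebras behind Theorem~\ref{thm:B}. Theorem~\ref{thm:C} is proved in section~\ref{S.red} and the Main Theorem in section~\ref{S.blocks}. The main new arguments are the proofs of Proposition~\ref{prop:Jordan} and Theorem~\ref{thm:compare}.

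\section{Notation and preliminaries}\label{S.not}

\subsection{}
Fix a set $S$ of primes containing $p$, and put $\La=\Zb[1/S]\subseteq\QQ$. This is a B\'ezout domain, so its finitely generated torsion-free modules are free. Its residue fields are algebraically closed. An element of $\QQ$ lies in $\La$ if and only if its image under every embedding $\QQ\to\QQ_\ell$, for every $\ell\notin S$, lies in $\Zb_\ell$.

If $R$ is a $\La$-algebra, then $\Rr_R(G)$ is the category of $R$-modules in $\Rr_\La(G)$. Hence product decompositions and $\La$-linear equivalences pass from $\La$ to $R$.

\subsection{}
Let $A$ be a $\La$-algebra which is free as a $\La$-module, and put $A_\QQ=A\otimes\QQ$. For idempotents $e,e'\in A_\QQ$, a \emph{morphism} $e\to e'$ is an element of $e'A_\QQ e$, and composition is multiplication. A morphism is \emph{integral} if it lies in $A$. An \emph{integral isomorphism} is an isomorphism which is integral together with its inverse.

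\subsection{}
Let $G$ be a unimodular locally pro-$p$ group, possibly finite, and let $\Hh_\La(G)$ be its algebra of locally constant, compactly supported distributions. Let $U$ be a compact open pro-$p$ subgroup and $e$ the idempotent attached to a smooth character $U\to\La^\times$. For the trivial character we write $e=e_U$. The algebra $A=e\Hh_\La(G)e$ has as a basis the non-zero elements $ege$, for $g$ in a set of representatives of $U\backslash G/U$. Let $\tau:A_\QQ\to\QQ$ be the coefficient of $e$. It satisfies $\tau(xy)=\tau(yx)$.

\begin{lemm}\label{lem:dual}
Let $e_1,e_2\in A_\QQ$ be idempotents. The pairing $\tau(xy)$ between $e_2A_\QQ e_1$ and $e_1A_\QQ e_2$ is non-degenerate. If $e_1,e_2\in A$, then $x\in e_2A_\QQ e_1$ is integral if and only if $\tau(xy)\in\La$ for all $y\in e_1Ae_2$.
\end{lemm}

\begin{proof}
We have $\tau(ege\cdot eg'e)=0$ unless $g'\in Ug^{-1}U$. If $ege\ne0$, then
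\begin{equation}\label{eq:pairing}
\tau(ege\cdot eg^{-1}e)=(U:U\cap gUg^{-1})^{-1}\in\La^\times.
\end{equation}
This proves the case $e_1=e_2=e$. The general case follows since $\tau(xy)=\tau(x\,e_1ye_2)$.
\end{proof}

\section{Gelfand--Graev idempotents}\label{S.GG}

Let $k$ be a finite field of characteristic $p$ and cardinality $q$, and put $\Gf_n=\GL_n(k)$. We use freely Green's classification of the irreducible $\QQ$-representations of $\Gf_n$ and his formula for their dimensions~\cite{Gr}.

\subsection{}\label{SS.product}
For a composition $\la=(\la_1,\dots,\la_t)$ of $n$, let $P_\la=L_\la N_\la$ be the block upper triangular parabolic subgroup, and put $e_\la=e_{N_\la}$. For $x\in\QQ[\Gf_a]$ and $y\in\QQ[\Gf_b]$, put
$$
x\times y=e_{(a,b)}\cdot(x\otimes y)\in\QQ[\Gf_{a+b}],
$$
where $x\otimes y\in\QQ[L_{(a,b)}]$. This product is associative, and $(x\times y)(x'\times y')=xx'\times yy'$. On idempotents it corresponds to Harish-Chandra induction. On $\QQ[\Gf_n]$ we use the normalized trace $\tr=q^{n(n-1)/2}\tau$, so that $\tr(x\times y)=\tr(x)\tr(y)$.

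For $u\in\Sym_t$, let $\dot u$ be the matrix which permutes the blocks of $\la$ according to $u$, preserving the order within each block. Put $b_u=e_{u\la}\dot ue_\la$. By the theorem of Howlett and Lehrer~\cite{HL}, this is an integral isomorphism $e_\la\to e_{u\la}$. Conjugation by $b_u$ permutes the factors of $x_1\times\dots\times x_t$, and $b_{uu'}=b_ub_{u'}$ when the lengths of $u,u'$ add.

\subsection{}
Let $\psi$ be the composite of the trace $k\to\mathbb F_p$ with a fixed non-trivial character of $\mathbb F_p$. Let $\g_n\in\La[\Gf_n]$ be the idempotent attached to the character $u\mapsto\psi(\sum_iu_{i+1,i})$ of the \emph{lower} unitriangular group $U^-$. It is fixed by all automorphisms of $k$. Put
$$
E_n=\g_n\La[\Gf_n]\g_n,\qquad\g_\la=\g_{\la_1}\times\dots\times\g_{\la_t},\qquad
\Delta_\la=e_\la\g_n,\qquad\nabla_\la=\g_ne_\la .
$$
The ring $E_n$ is commutative, and $\Delta_\la:\g_n\to\g_\la$ and $\nabla_\la:\g_\la\to\g_n$ are integral morphisms. The next two lemmas are well known.

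\begin{lemm}\label{lem:Rodier}
The map $x_1\otimes\dots\otimes x_t\mapsto(x_1\times\dots\times x_t)\Delta_\la$ is a bijection
$$
\bigotimes_i\La[\Gf_{\la_i}]\g_{\la_i}\longrightarrow e_\la\La[\Gf_n]\g_n,
$$
and the symmetric statement holds for $\nabla_\la$. For $x_i\in E_{\la_i}$, we have
\begin{equation}\label{eq:merge}
\tr\big(\nabla_\la(x_1\times\dots\times x_t)\Delta_\la\big)=|N_\la|^{-1}\prod_i\tr(x_i).
\end{equation}
\end{lemm}

\begin{proof}
The group $\Gf_n$ is the union of the sets $P_\la wU^-$, for permutation matrices $w$. If $w\notin L_\la$, then $w^{-1}N_\la w$ contains a negative simple root subgroup, so $e_\la g\g_n=0$ for $g\in P_\la wU^-$. The remaining set is $N_\la L_\la N_\la^-$, on which the factorization is unique. Moreover $\g_n$ is the product of $\bigotimes_i\g_{\la_i}$ and the idempotent of a character of $N_\la^-$. This gives the bijection. It also gives $\tau(e_\la x\g_n)=|N_\la|^{-2}\tau(x)$ for $x=\bigotimes_ix_i$, which is~\eqref{eq:merge}.
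\end{proof}

\begin{lemm}\label{lem:full}
The $\g_\la$ generate $\La[\Gf_n]$ as a two-sided ideal.
\end{lemm}

\begin{proof}
Otherwise they all kill some irreducible representation $V$ over a residue field of $\La$. Take $\la$ as fine as possible with $e_\la V\ne0$. Then $e_\la V$ is a cuspidal representation of $L_\la$. Irreducible cuspidal representations are generic in every characteristic other than $p$ (see~\cite[III.1]{Vi1}), so $\g_\la V\ne0$, a contradiction.
\end{proof}

\subsection{}\label{SS.words}
A \emph{letter} of degree $d$ is an irreducible cuspidal $\QQ$-representation $\rho$ of $\Gf_d$. Put $q_\rho=q^d$, and let $\e_\rho$ be the $\rho$-component of $\g_d$. It is a primitive idempotent. Since $\dim\rho=\prod_{i<d}(q^i-1)$, we have
\begin{equation}\label{eq:treps}
\tr(\e_\rho)=(q_\rho-1)^{-1}.
\end{equation}
For a \emph{word} $w=\rho_1\cdots\rho_r$ of total degree $n$, put $\e_w=\e_{\rho_1}\times\dots\times\e_{\rho_r}$ and $v_w=\e_w\g_n$. By Lemma~\ref{lem:Rodier}, $v_w$ is a basis of the space of morphisms $\g_n\to\e_w$. For words $w_i$ of degree $\la_i$, we have
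\begin{equation}\label{eq:split}
(v_{w_1}\times\dots\times v_{w_t})\Delta_\la=v_{w_1\cdots w_t}.
\end{equation}
The $\e_w$ generate $\QQ[\Gf_n]$ as an ideal, so $\g_n=\sum_wy_wv_w$ for some morphisms $y_w:\e_w\to\g_n$. Taking products, we obtain:
\begin{itemize}
\item[$(*)$] $\g_\la$ is a direct summand of a sum of objects $\e_w$, and a morphism with target $\g_\la$ is determined by its composites with the $v_{w_1}\times\dots\times v_{w_t}$.
\end{itemize}

For two letters, the isomorphism $b_{(12)}:\e_{\rho\rho'}\to\e_{\rho'\rho}$ satisfies $b_{(12)}v_{\rho\rho'}=\kappa(\rho,\rho')v_{\rho'\rho}$, for some $\kappa(\rho,\rho')\in\QQ^\times$. Put $\s=\kappa(\rho,\rho')^{-1}b_{(12)}\e_{\rho\rho'}$. Applying $\s$ in positions $i,i+1$ of a word gives $\s_i:\e_w\to\e_{s_iw}$, where $s_i=(i,i+1)$. By~\eqref{eq:split},
\begin{equation}\label{eq:sv}
\s_iv_w=v_{s_iw}.
\end{equation}
We omit the source of $\s_i$ from the notation. The definitions of $v_w$ and $\s_i$ commute with automorphisms of $k$.

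\begin{lemm}\label{lem:Hecke}
The $\s_i$ satisfy the braid relations, and on $\e_w$ we have
\begin{equation}\label{eq:quad}
\s_i^2=1\ \text{ if }\rho_i\ne\rho_{i+1},\qquad(\s_i-1)(\s_i+q_{\rho_i})=0\ \text{ if }\rho_i=\rho_{i+1}.
\end{equation}
Their products $T_u$ along reduced expressions, for $u\in\Sym_r$ with $uw=w'$, form a basis of the morphisms $\e_w\to\e_{w'}$. If $u\ne1$, then $\tr(T_u)=0$.
\end{lemm}

\begin{proof}
The product along a reduced expression for $u$ is $b_u\e_w$ divided by the product of the $\kappa(\rho_i,\rho_j)$ over the inversions $i<j$ of $u$. This gives the braid relations and the vanishing of the trace. The basis statement is Mackey's formula for cuspidal representations.

If $\rho\ne\rho'$, then $\s^2$ is a scalar on $\e_{\rho\rho'}$, equal to $1$ by~\eqref{eq:sv}. The representation induced from $\rho\otimes\rho$ has two constituents, and the dimension of the generic one is $q_\rho$ times that of the other. By~\eqref{eq:sv}, $\s$ has eigenvalue $1$ on the generic one. As $\tr(\s)=0$, its other eigenvalue is $-q_\rho$.
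\end{proof}

\subsection{}
Let $z_{a,b}$ be the central element of $\QQ[\Gf_a\times\Gf_b]$ which acts on an irreducible $\pi\otimes\pi'$ by $\prod\kappa(\rho,\rho')$, where $\rho$ and $\rho'$ run, with multiplicity, over the cuspidal supports of $\pi$ and $\pi'$. Define
$$
\s_{a,b}=b_{(12)}z_{a,b}^{-1}:e_{(a,b)}\to e_{(b,a)},
$$
with $\s_{a,b}=1$ if $ab=0$. Then $\s_{a,b}(x\times y)=(y\times x)\s_{a,b}$. On $\e_w\times\e_{w'}$, it is the morphism $T_u$ which moves $w$ past $w'$.

\begin{lemm}\label{lem:sigma}
The element $z_{a,b}$ is a unit of $\La[\Gf_a\times\Gf_b]$. Hence $\s_{a,b}$ is an integral isomorphism.
\end{lemm}

\begin{proof}
By~\eqref{eq:split}, \eqref{eq:sv} and $(*)$, we have $\s_{a,b}\Delta_{(a,b)}=\Delta_{(b,a)}$, that is,
$$
z_{a,b}^{-1}\Delta_{(a,b)}=b_{(12)}^{-1}\Delta_{(b,a)}.
$$
By Lemma~\ref{lem:Rodier}, the integral morphisms $\g_{a+b}\to\g_a\times\g_b$ form a free $E_a\otimes E_b$-module with basis $\Delta_{(a,b)}$. The right hand side is also a basis, since $b_{(12)}$ is an integral isomorphism. Thus $z_{a,b}(\g_a\otimes\g_b)$ is a unit of $E_a\otimes E_b$.

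Now let $\la,\mu$ be compositions of $a,b$. Since cuspidal support is additive, $z_{a,b}(\g_\la\otimes\g_\mu)$ is the product over all $i,j$ of the images of the units $z_{\la_i,\mu_j}(\g_{\la_i}\otimes\g_{\mu_j})$. So $z_{a,b}^{\pm1}(\g_\la\otimes\g_\mu)$ is integral. As $z_{a,b}$ is central, Lemma~\ref{lem:full} completes the proof.
\end{proof}

\begin{lemm}\label{lem:fingen}
The integral morphisms between the objects $\g_\la$ are generated, under composition, the product $\times$ and $\La$-linear combination, by the rings $E_n$ and the morphisms $\Delta_\la$, $\nabla_\la$ and $\s_{a,b}(\g_a\times\g_b)$.
\end{lemm}

\begin{proof}
By the Bruhat decomposition, $\g_\mu\La[\Gf_n]\g_\la$ is spanned by elements $\g_\mu y\,(e_\mu we_\la)\,x\g_\la$, where $x\in L_\la$, $y\in L_\mu$, and $w$ is a permutation of minimal length in its double coset. For such $w$, we have $N_\la(L_\la\cap w^{-1}N_\mu w)=N_\nu$ for a refinement $\nu$ of $\la$, and symmetrically for $\mu$. Hence $e_\mu we_\la=b_u:e_\nu\to e_{u\nu}$, where $u\nu$ refines $\mu$.

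Apply Lemma~\ref{lem:Rodier} in each factor of $L_\la$ and $L_\mu$. We get $e_\nu x\g_\la=x'\Delta$ and $\g_\mu ye_{u\nu}=\nabla y'$, with $x'\in\La[L_\nu]$ and $y'\in\La[L_{u\nu}]$, where $\Delta:\g_\la\to\g_\nu$ and $\nabla:\g_{u\nu}\to\g_\mu$ are products of generators. Moving $y'$ past $b_u$, our element becomes $\nabla b_ux''\Delta$ with $x''\in\bigotimes_iE_{\nu_i}$. Finally, $b_u$ is a composite of adjacent crossings $\s_{a,b}z_{a,b}$, and Lemma~\ref{lem:sigma} applies.
\end{proof}

\section{Colours and Jordan decomposition}\label{S.Jordan}

\subsection{}\label{SS.colours}
Let $X$ be the direct limit, along the norm maps, of the groups of $\QQ$-characters of the multiplicative groups of the finite subfields of $\overline k$. It is a torsion group. Write $X=X_S\times X^S$, where $X_S$ is the product of the $\ell$-primary parts for $\ell\in S$. Letters $\rho_x$ of degree $d$ correspond to orbits of cardinality $d$ of $x\mapsto x^q$ on $X$. The cuspidal support of an irreducible representation of $\Gf_n$ thus gives a $q$-stable multiset of $n$ elements of $X$, its \emph{label}. The representations with a given label form a Lusztig series.

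A \emph{colour} is a $q$-orbit in $X_S$, and the colour of $\rho_x$ is the orbit of the projection of $x$. The projection of a label to $X_S$ is a sum of colours $\bc=\sum n_ic_i$, called its \emph{content}. Let $e_\bc$ be the sum of the central idempotents of all irreducible representations of content $\bc$. By Brou\'e--Michel~\cite{BM}, the prime-to-$\ell$ part of the label is constant on $\ell$-blocks, for $\ell\ne p$. Hence $e_\bc\in\La[\Gf_n]$.

For a colour $c$ of cardinality $f$ and a composition $\la$ of $n$, we have $e_{nc}e_{f\la}=e_{\la_1c}\times\dots\times e_{\la_tc}$, while $e_{nc}e_\mu=0$ if some part of $\mu$ is not divisible by $f$. We write $\g^c_\la$, $E^c_n$, $\Delta^c_\la$, $\nabla^c_\la$ for the products of $e_{nc}$ with $\g_{f\la}$, $E_{fn}$, $\Delta_{f\la}$, $\nabla_{f\la}$. The trivial colour is denoted by $1$.

If $\bc=\sum_{i=1}^tn_ic_i$ with the $c_i$ distinct, and $P$ is the corresponding standard parabolic subgroup, then
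\begin{equation}\label{eq:content}
e_\bc=\sum_{g\in\Gf_n/P}g\,(e_{n_1c_1}\times\dots\times e_{n_tc_t})\,g^{-1}.
\end{equation}
Indeed, the right hand side is central and kills the representations of other contents. An irreducible $\pi$ of content $\bc$ is induced from a unique $\bigotimes_i\pi_i$ with $\pi_i$ of content $n_ic_i$. So the trace of the right hand side on $\pi$ is $(\Gf_n:P)\prod_i\dim\pi_i=\dim\pi$.

\subsection{}\label{SS.j}
Fix a colour $c$ of cardinality $f$ and an element $\alpha\in c$. Let $k'/k$ be the extension of degree $f$. For $x\in X^S$, the $q$-orbit of $\alpha x$ meets $\alpha X^S$ in a single $q^f$-orbit. Hence
$$
j:\rho_x\mapsto\rho_{\alpha x}
$$
is a bijection from the letters of colour $1$ over $k'$ to the letters of colour $c$ over $k$. It multiplies degrees by $f$, so $q_{j\rho}=q_\rho$.

Let $\Cc^c(k)$ be the strict monoidal $\QQ$-linear category whose objects are the formal products of the $\g^c_n$ and the $\e_\rho$ with $\rho$ of colour $c$. Its morphisms are those between the corresponding idempotents, and are zero between objects of different degrees.

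\begin{prop}\label{prop:Jordan}
There is a strict monoidal isomorphism $\Jj:\Cc^1(k')\to\Cc^c(k)$ such that
$$
\Jj(\e_\rho)=\e_{j\rho},\qquad\Jj(\g^1_n)=\g^c_n,\qquad\Jj(\s_i)=\s_i,\qquad\Jj(v_w)=v_{jw}.
$$
It preserves $\tr$. A morphism $x:\g^1_\la\to\g^1_\mu$ is integral if and only if $\Jj(x)$ is integral.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:Hecke} and the equality $q_{j\rho}=q_\rho$, the first and third rules define an isomorphism between the monoidal subcategories of words. It preserves $\tr$, by~\eqref{eq:treps}, and it extends to the additive idempotent completions. By $(*)$, these contain $\g_n^1$ and $\g_n^c$. Each of these objects represents the functor $\e_w\mapsto\QQ v_w$ on words of the relevant degree, with action given by~\eqref{eq:sv}. By Yoneda's lemma, there is a unique isomorphism from the image of $\g^1_n$ to $\g^c_n$ which matches $v_w$ with $v_{jw}$. Transport along these isomorphisms and their products defines $\Jj$. It preserves $\tr$, because every object is a summand of a sum of words.

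We next check that $\Jj$ takes the generators of Lemma~\ref{lem:fingen} to integral morphisms. By $(*)$, the morphism $\Delta_\la$ is characterized by~\eqref{eq:split}, and $\s_{a,b}(\g_a\times\g_b)$ is characterized by
$$
(v_{w'}\times v_w)\s_{a,b}=T_u(v_w\times v_{w'}).
$$
So $\Jj$ takes $\Delta^1_\la$ to $\Delta^c_\la$, and takes $\s_{a,b}$ to $\s_{fa,fb}$, which is integral by Lemma~\ref{lem:sigma}. By Lemmas~\ref{lem:dual} and~\ref{lem:Rodier}, the morphism $\nabla_\la$ is characterized by~\eqref{eq:merge}. So $\Jj(\nabla^1_\la)$ is a power of $p$ times $\nabla^c_\la$.

It remains to treat $E^1_n$. An element $x\in E_n\otimes\QQ$ is determined by the scalars $x(w)$ such that $v_wx=x(w)v_w$. Here $x(w)$ is the scalar by which $x$ acts on $\g_n\pi$, where $\pi$ is the generic representation with cuspidal support $w$. By construction, $\Jj(x)(jw)=x(w)$.

Fix $\ell\notin S$ and an embedding $\QQ\to\QQ_\ell$. We use the following theorem of Bonnaf\'e and Rouquier~\cite[Th\'eor\`eme~B$'$]{BR}. Let $\mathsf L$ be a twisted Levi subgroup of a finite reductive group $\Gf$, and let $t$ be a semisimple $\ell'$-element of $\mathsf L^*$ whose centralizer in the algebraic group dual to $\Gf$ lies in that dual to $\mathsf L$. Then the summands of $\Zb_\ell[\mathsf L]$ and $\Zb_\ell[\Gf]$ attached to $t$ are Morita equivalent, by an equivalence which induces $\pm R_{\mathsf L}^{\Gf}$ on characters.

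Take $\mathsf L=\GL_n(k')$ and $\Gf=\GL_{fn}(k)$. Then $\alpha$ defines a central element of $\mathsf L^*$ with centralizer $\mathsf L^*$. Take $t=\alpha u$, where $u$ runs over the semisimple classes of order prime to $S$ and to $\ell$. The hypothesis holds because $\alpha$ is a power of $t$. Twisting by $\alpha\circ\det$ and summing over $u$, we get a Morita equivalence between $e_{n\cdot1}\Zb_\ell[\mathsf L]$ and $e_{nc}\Zb_\ell[\Gf]$. It takes the series with cuspidal support $w$ to the series with cuspidal support $jw$. It also matches their generic members: the generic character of a series is the signed average of its Deligne--Lusztig characters~\cite[Theorem~10.7]{DL}, and Lusztig induction is transitive.

The image of $\Zb_\ell[\mathsf L]\g^1_n$ is therefore a projective module with the same character as $\Zb_\ell[\Gf]\g^c_n$, so is isomorphic to it. The resulting isomorphism of endomorphism rings preserves the scalars on irreducible constituents, so it coincides with $\Jj$. As this holds for all $\ell\notin S$ and all embeddings, $\Jj(E_n^1)=E^c_n$.

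Thus $\Jj$ preserves integrality. Conversely, if $\Jj(x)$ is integral, then $\tr(xy)=\tr(\Jj(x)\Jj(y))$ lies in $\La$ for every integral $y:\g_\mu^1\to\g^1_\la$. So $x$ is integral, by Lemma~\ref{lem:dual}.
\end{proof}

By Lemma~\ref{lem:full}, the $\g^c_\la$ generate the ideal $e_{nc}\La[\Gf_{fn}]$. So Theorem~\ref{thm:A} follows.

\section{Level zero Hecke algebras}\label{S.zero}

Let $G=\GL_m(D)$ and $k=k_D$. Put $K=\GL_m(\Oo_D)$, and let $K^1$ be the kernel of $K\to\Gf_m$. We study the algebra
$$
H=H(m,D)=e_{K^1}\Hh_\La(G)e_{K^1},
$$
which contains $\La[\Gf_m]$. Write $[g]=e_{K^1}ge_{K^1}$, and extend $\tr$ to $H_\QQ$ by $\tr=q^{m(m-1)/2}\tau$. In this notation, $\Ss_\La(m,D)=\bigoplus_{\la,\mu}\g^1_\mu H\g^1_\la$.

\subsection{}\label{SS.Pi}
Fix a uniformizer $\varpi$ of $D$. The map $x\mapsto\varpi^{-1}x\varpi$ induces a generator $\h$ of ${\rm Gal}(k/k_F)$. It acts on the group algebras, and on letters by $\h\rho=\rho\circ\h^{-1}$. Choose a power $N$ of $|k_F|$ such that $\h^{-1}(t)=t^N$ on $k$. Then $\h\rho_x=\rho_{x^N}$, so $\h$ also acts on colours.

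Define $\Pi\in G$ by $\Pi(x_1,\dots,x_m)=(\varpi^{-1}x_m,x_1,\dots,x_{m-1})$. If $a+b=m$, then $\Pi^b$ conjugates the preimage of $N_{(a,b)}$ in $K$ onto that of $N_{(b,a)}$. We therefore have integral isomorphisms
$$
\omega_{a,b}=\Pi^be_{(a,b)}=[\Pi^b]:e_{(a,b)}\to e_{(b,a)},\qquad
\xi_{a,b}=\omega_{b,a}\s_{a,b}:e_{(a,b)}\to e_{(a,b)}.
$$
They satisfy
\begin{equation}\label{eq:natural}
\omega_{a,b}(x\times y)=(\h(y)\times x)\omega_{a,b},\qquad\xi_{a,b}(x\times y)=(\h(x)\times y)\xi_{a,b}.
\end{equation}

\begin{lemm}\label{lem:affgen}
The integral morphisms in $H$ between the objects $\g^1_\la$ are generated by those lying in $\La[\Gf_m]$ and by the automorphisms $\xi_{a,b}^{\pm1}$ of the objects $\g^1_\mu\times\g^1_\nu$, where $\mu,\nu$ are compositions of $a\geqslant1$ and $b\geqslant0$.
\end{lemm}

\begin{proof}
Call ${\rm diag}(\varpi^{-n_1},\dots,\varpi^{-n_m})$ \emph{dominant} if $n_1\geqslant\dots\geqslant n_m$. The Iwahori decomposition of $K^1$ gives $[y][y']=[yy']$ for dominant $y,y'$. The dominant element with exponents $(1^a,0^b)$ lies in $\Pi^aK$. So the Cartan decomposition shows that $H$ is generated by $\La[\Gf_m]$ and the $\omega_{b,a}^{\pm1}$, hence by $\La[\Gf_m]$ and the $\xi_{a,b}^{\pm1}$.

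The idempotent $e_{m\cdot1}$ commutes with these generators. By Lemma~\ref{lem:full}, it is a sum of elements $x\g^1_\la y$ with $x,y\in\La[\Gf_m]$. By the same lemma and~\eqref{eq:natural}, the element $\xi_{a,b}^{\pm1}e_{m\cdot1}=\xi_{a,b}^{\pm1}(e_{a\cdot1}\times e_{b\cdot1})$ is a sum of elements $x\,\xi_{a,b}^{\pm1}(\g^1_\mu\times\g^1_\nu)\,y$. Substituting into a product of generators gives the result.
\end{proof}

\subsection{}
The extended affine Weyl group $W_r=\ZZ^r\rtimes\Sym_r$ acts on words of length $r$: the element $n\in\ZZ^r$ applies $\h^{n_i}$ to the $i$th letter. It is generated by the $s_i$ and an element $\zeta$ of length zero, with $\zeta s_{r-1}\cdots s_1=(1,0,\dots,0)$. Its braid group $B_r$ has generators $\s_1,\dots,\s_{r-1},\omega$, subject to the braid relations among the $\s_i$ and
\begin{equation}\label{eq:braid}
\omega\s_i=\s_{i+1}\omega\quad(i\leqslant r-2),\qquad\omega^2\s_{r-1}=\s_1\omega^2.
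\end{equation}
For $x\in W_r$, let $T_x\in B_r$ be the lift of a reduced expression, with $T_\zeta=\omega$. Put
$$
\xi_1=\omega\s_{r-1}\cdots\s_1,\qquad\xi_{i+1}=\s_i^{-1}\xi_i\s_i^{-1},\qquad\xi^n=\prod_i\xi_i^{n_i}.
$$
We recall the following standard facts (cf.~\cite[\S2]{Lu}). The $\xi_i$ commute with each other, and $\xi_i$ commutes with $\s_h$ for $h\ne i-1,i$. If $n_1\geqslant\dots\geqslant n_r$, then $T_n=\xi^n$. We have $T_{s_ix}=\s_i^{\pm1}T_x$ and $T_{xs_i}=T_x\s_i^{\pm1}$. Finally, in terms of the generators $\s_i,\xi_1$, the relations~\eqref{eq:braid} are equivalent to the statement that $\xi_1$ commutes with $\xi_2$ and with $\s_h$ for $h\geqslant2$.

Let $\Aa$ be the category whose objects are the $\e_w$, for words of degree $m$, with morphisms in $H_\QQ$. If the last letter of $w$ has degree $b$, put $\omega=\omega_{m-b,b}\e_w:\e_w\to\e_{\zeta w}$.

\begin{prop}[cf.~\cite{Mo,GSZ}]\label{prop:pres}
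The category $\Aa$ is generated by the isomorphisms $\s_i$, $\omega$ and their inverses. Its defining relations are those of the groups $B_r$ together with~\eqref{eq:quad}. The $T_x$, for $x\in W_r$ with $xw=w'$, form a basis of the morphisms $\e_w\to\e_{w'}$.
\end{prop}

\begin{proof}
The relations~\eqref{eq:braid} hold by~\eqref{eq:natural}, since $\h(\s)=\s$. For $x=nu\in W_r$, let $\dot x$ be $\dot u$ followed by multiplication by $\varpi^{-n_i}$ on the $i$th block. Consider the affine Bruhat decomposition relative to the parahoric subgroups attached to $w$ and $w'$. By cuspidality, only the double cosets of the $\dot x$ with $xw=w'$ support a non-zero morphism $\e_w\to\e_{w'}$. These double cosets are distinct, and on each the morphisms are the multiples of $b_x=\e_{w'}\dot x\e_w$. The Iwahori decomposition gives $b_{xy}=b_xb_y$ when lengths add. (These are the usual level zero computations; see~\cite{Mo} and~\cite[\S1]{GSZ}.) Hence the isomorphism $T_x$ is a non-zero multiple of $b_x$, and the $T_x$ form a basis.

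In the category defined by the generators and relations, the span of the $T_x$ is stable under composition with the generators. So the $T_x$ span that category, which therefore maps isomorphically onto $\Aa$.
\end{proof}

If $w$ has length $t$ and degree $a$, then on $\e_w\times\e_{w'}$ we have
\begin{equation}\label{eq:xiab}
\xi_{a,b}=\omega^t\,T_u=T_{(1^t,0^{r-t})}=\xi_1\cdots\xi_t,
\end{equation}
where $u$ moves $w$ past $w'$. Suppose next that the letters in positions $h,h+1$ of a word lie in different $\h$-orbits. This property is preserved by $\ZZ^r$ and by $s_h$, and $\s_h^{-1}=\s_h$ on all such words. On them we therefore have, for all $n\in\ZZ^r$,
\begin{equation}\label{eq:shuffle}
\s_h\,\xi^n\,\s_h=\xi^{s_h(n)},\qquad\s_h\,T_n\,\s_h=T_{s_h(n)}.
\end{equation}

\subsection{}\label{SS.classes}
Say that two contents of degree $m$ are \emph{equivalent} if they become equal when each colour is replaced by its $\h$-orbit. For an equivalence class $\fs$, put $e_\fs=\sum_{\bc\in\fs}e_\bc$. Then $\sum_\fs e_\fs=1$.

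Fix $\fs$, and choose in it a content $r_1c_1+\dots+r_lc_l$ whose colours lie in distinct $\h$-orbits. For a tuple $\bl=(\la^1,\dots,\la^l)$ of compositions of $r_1,\dots,r_l$, put
$$
\g_\bl=\g^{c_1}_{\la^1}\times\dots\times\g^{c_l}_{\la^l}.
$$

\begin{lemm}\label{lem:classes}
The idempotent $e_\fs$ is central in $H$, and the $\g_\bl$ generate the two-sided ideal $e_\fs H$.
\end{lemm}

\begin{proof}
By Proposition~\ref{prop:pres}, there are no non-zero morphisms between words with inequivalent contents. So $e_\fs$ is central. Let $\bc\in\fs$. By~\eqref{eq:content}, $e_\bc$ lies in the ideal generated by a product of idempotents $e_{nc}$. The integral isomorphisms $\s_{a,b}$ permute the factors of such a product, and $\xi_{a,b}$ applies $\h$ to the colour of the first factor. So the product is integrally isomorphic to a multiple of $e_{r_1c_1}\times\dots\times e_{r_lc_l}$ by some $e_\mu$. This lies in the ideal generated by the $\g_\bl$, by Lemma~\ref{lem:full}.
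\end{proof}

Let $f_i=|c_i|$, and let $g_i$ be the cardinality of the $\h$-orbit of $c_i$. Choose $\alpha_i\in c_i$, and let $k_i/k$, $j_i$ and $\Jj_i$ be the extension, the bijection and the functor of paragraph~\ref{SS.j}. As $\h^{g_i}$ fixes $c_i$, there is an integer $N_i=N^{g_i}q^{u}$, with $u\geqslant0$, such that $\alpha_i^{N_i}=\alpha_i$. Define $\h_i\in{\rm Gal}(k_i/k_F)$ by $\h_i^{-1}(t)=t^{N_i}$. Since $(\alpha_ix)^{N_i}=\alpha_ix^{N_i}$, we have
\begin{equation}\label{eq:equivariant}
j_i\circ\h_i=\h^{g_i}\circ j_i.
\end{equation}
Let $F_i/F$ be the unramified extension whose residue field is the fixed field of $\h_i$. Let $D_i$ be the cyclic division algebra over $F_i$ which has residue field $k_i$ and whose uniformizer induces $\h_i$, as in paragraph~\ref{SS.Pi}. An automorphism of $k_i/k$ fixing $\alpha_i$ is trivial, so $\h_i$ has the same order as $\h^{g_i}$. This gives the degrees stated in the introduction.

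\subsection{}
Put $H'=\bigotimes_iH(r_i,D_i)$ and $\g'_\bl=\bigotimes_i\g^1_{\la^i}$. We give $H'$ the tensor product of the traces $\tr$.

\begin{theo}\label{thm:compare}
There are $\La$-linear bijections $\g'_\bm H'\g'_\bl\to\g_\bm H\g_\bl$ compatible with composition. Hence
$$
\bigoplus_{\bl,\bm}\g_\bm H\g_\bl\cong\bigotimes_{i=1}^l\Ss_\La(r_i,D_i),
$$
and this algebra is Morita equivalent to $e_\fs H$.
\end{theo}

\begin{proof}
The last assertion follows from Lemma~\ref{lem:classes}. We construct the bijections in four steps.

\medskip
\emph{Step 1: a functor on words.} Let $\Aa'$ be the category whose objects are the tuples $(w_1,\dots,w_l)$, with $w_i$ a word of colour $1$ and degree $r_i$ over $k_i$, and whose morphisms are taken in $H'_\QQ$. Send such a tuple to the concatenation $(j_1w_1)\cdots(j_lw_l)$. We call $j_iw_i$ the $i$th \emph{segment}, and let $o_i$ be the number of letters before it. On the generators of the $i$th factor, define $\Phi:\Aa'\to\Aa$ by
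$$
\Phi(\s_h)=\s_{o_i+h},\qquad\Phi(\xi_1)=\xi_{o_i+1}^{g_i}.
$$
The targets are correct, by~\eqref{eq:equivariant}. If $h$ and $h+1$ are positions in the $i$th segment, then
\begin{equation}\label{eq:power}
\xi_{h+1}^{g_i}=\s_h^{-1}\xi_h\,\s_h^{-2}\,\xi_h\cdots\s_h^{-2}\,\xi_h\s_h^{-1}=\s_h^{-1}\xi_h^{g_i}\s_h^{-1}.
\end{equation}
Indeed, each $\s_h^{-2}$ here is applied to two letters of colours $\h^uc_i$ and $c_i$, with $0<u<g_i$. These letters are different, so $\s_h^{-2}=1$.

It follows that $\Phi(\xi_h)=\xi_{o_i+h}^{g_i}$ for all $h$. In particular, $\Phi(\xi_1)$ commutes with $\Phi(\xi_2)$. The other braid group relations, and the commutation of different factors, hold already in $B_r$. The relations~\eqref{eq:quad} are preserved since $q_{j_i\rho}=q_\rho$. So $\Phi$ is well defined, by Proposition~\ref{prop:pres}.

\medskip
\emph{Step 2: $\Phi$ is fully faithful and preserves $\tr$.} Call $n\in\ZZ^r$ \emph{admissible} if, on the $i$th segment, its entries are non-increasing and divisible by $g_i$, for each $i$. We can sort such an $n$ into non-increasing order by adjacent transpositions which only exchange letters from different segments. Hence $T_n=\xi^n$ on our words, by~\eqref{eq:shuffle}. Let $n'$ be obtained from $n$ by dividing the $i$th segment by $g_i$, and let $T'_{n'}$ be the corresponding tensor product of basis elements in $\Aa'$. Then $\Phi(T'_{n'})=T_n$.

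Suppose that $x\in W_r$ takes one word in the image of $\Phi$ to another. As the $c_i$ lie in distinct $\h$-orbits, $x$ preserves the segments, and its translation part is divisible by $g_i$ on the $i$th one. So $x=unu'$, where $n$ is admissible and the permutations $u,u'$ preserve the segments. Thus $T_x=\beta T_n\beta'$, where $\beta,\beta'$ are products of $\s_h^{\pm1}$ within segments. Therefore $\Phi$ is full.

In the same way, the morphisms of $\Aa'$ are spanned by the $\beta T'_{n'}\beta'$. If $n'\ne0$, then such a morphism and its image are both supported outside the maximal compact subgroups, so both have trace zero. If $n'=0$, their traces agree by Proposition~\ref{prop:Jordan}. So $\Phi$ preserves $\tr$, and it is faithful by Lemma~\ref{lem:dual}.

\medskip
\emph{Step 3: extension to the $\g'_\bl$.} On morphisms lying in the finite group algebras, put
$$
\Phi(x_1\otimes\dots\otimes x_l)=\Jj_1(x_1)\times\dots\times\Jj_l(x_l).
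$$
On words this agrees with Step 1. By $(*)$, we can write $\g'_\bl=\sum y_av_a$ and $\g'_\bm=\sum y_bv_b$, where the $v$'s are finite morphisms to objects of $\Aa'$ and the $y$'s are finite morphisms back. The rule
$$
\Phi(x)=\sum_{a,b}\Phi(y_b)\,\Phi(v_bxy_a)\,\Phi(v_a)
$$
is the unique extension of $\Phi$ to these direct summands. It gives bijections $\g'_\bm H'_\QQ\g'_\bl\to\g_\bm H_\QQ\g_\bl$ which preserve composition and $\tr$.

\medskip
\emph{Step 4: integrality.} We first show that $\Phi$ takes the generators of Lemma~\ref{lem:affgen} to integral morphisms. For the finite ones, this is Proposition~\ref{prop:Jordan}. Let $\xi'$ be the automorphism $\xi_{a,b}$ in the $i$th factor of $\g'_\bl$, where $\la^i$ is the concatenation of compositions of $a$ and $b$. Put $a'=f_ia$ and $h=\sum_{u<i}f_ur_u$, and define
$$
\Xi=(\s_{h,a'}\times1)^{-1}\ \xi_{a',m-a'}^{g_i}\ (\s_{h,a'}\times1).
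$$
By Lemma~\ref{lem:sigma}, this is an integral automorphism of $e_{(h,a',m-h-a')}$. It satisfies
\begin{equation}\label{eq:Xi}
\Xi\,(x\times y\times y')=(x\times\h^{g_i}(y)\times y')\,\Xi,
\end{equation}
so it commutes with $\g_\bl$.

Consider an object of $\Aa'$ whose $i$th word begins with $t$ letters of total degree $a$. By~\eqref{eq:xiab} and~\eqref{eq:shuffle}, on its image we have
$$
\Xi=(\xi_{o_i+1}\cdots\xi_{o_i+t})^{g_i}=\Phi(\xi_{a,b}).
$$
Now let $v$ be a product of morphisms $v_w$, with source $\g'_\bl$, as in $(*)$. Let $\tilde v$ be obtained by applying $\h_i$ to the factors of $v$ which make up the first $a$ coordinates of the $i$th group. Then $\tilde v\xi'=\xi_{a,b}v$, by~\eqref{eq:natural}. Applying $\Phi$, and then using~\eqref{eq:Xi} and~\eqref{eq:equivariant}, we get
$$
\Phi(\tilde v)\Phi(\xi')=\Xi\,\Phi(v)=\Phi(\tilde v)\,\Xi.
$$
By $(*)$, we deduce $\Phi(\xi')=\Xi\g_\bl$. Thus $\Phi(\xi')$ and its inverse are integral.

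So $\Phi$ preserves integrality. Conversely, if $\Phi(x)$ is integral, then $\tr(xy)=\tr(\Phi(x)\Phi(y))\in\La$ for every integral $y$. So $x$ is integral, by Lemma~\ref{lem:dual}.
\end{proof}

\section{Reduction to level zero}\label{S.red}

\subsection{}
We recall what we need from the theory of semisimple types. The \emph{endo-parameter} of an irreducible representation of $G$ is the formal sum of the endo-classes of its supercuspidal support, weighted by degree. To an endo-parameter $\ft$ for $G$, the constructions of~\cite{SS6,SS16} attach:
\begin{itemize}
\item[$\bullet$] a compact open pro-$p$ subgroup $J^1_\ft$ of $G$, with an irreducible $\QQ$-representation $\eta_\ft$;
\item[$\bullet$] a subgroup $B_\ft^\times\cong\prod_j\GL_{m_j}(D'_j)$ of $G$, where $D'_j$ is a central division algebra over a finite extension of $F$, such that $K_\ft=\prod_j\GL_{m_j}(\Oo_{D'_j})$ normalizes $J_\ft^1$.
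\end{itemize}
In~\cite{Ch} these are written $\mathbf J^1_{max}$, $\boldsymbol\eta_{max}$, $B_L^\times$ and $K_L$. In level zero they are $K^1$, the trivial character, $G$ and $K$. The construction of $(J_\ft^1,\eta_\ft)$ involves only $p$-power roots of unity, and commutes with reduction to any residue field of $\La$ (see~\cite{MS}). Let $K^1_\ft$ be the pro-$p$ radical of $K_\ft$, and put $H_\ft=\bigotimes_jH(m_j,D'_j)$.

\begin{theo}[{\cite{SS16}, \cite[Theorem~3.46, \S\S4--5]{Ch}}]\label{thm:Chinello}
\leavevmode
\begin{enumerate}
\item Over an algebraically closed field of characteristic different from $p$, the representation $\cInd_{J^1_\ft}^G\eta_\ft$ is a progenerator of the sum of the blocks with endo-parameter $\ft$.
\item Over $\QQ$, the algebra $\Hh(G,\eta_\ft)$ is a direct sum of lines indexed by $y\in K^1_\ft\backslash B_\ft^\times/K^1_\ft$. The line indexed by $y$ consists of all elements supported on $J^1_\ft yJ^1_\ft$. There is an algebra isomorphism $\Theta:H_\ft\otimes\QQ\to\Hh(G,\eta_\ft)$ which takes $[y]$ into this line.
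\end{enumerate}
\end{theo}

\subsection{}
The next lemma shows that integrality of $\Theta$ is automatic, up to a twist.

\begin{lemm}\label{lem:rigid}
Let $A=\bigoplus_y\La a_y[y]$ be a subalgebra of $H_\ft\otimes\QQ$, where $a_y\in\QQ^\times$ and $a_ya_{y^{-1}}\in\La^\times$ for all $y$. Then there is a character $\chi:B^\times_\ft\to\QQ^\times$, trivial on $K_\ft$, such that the automorphism $[y]\mapsto\chi(y)[y]$ takes $H_\ft$ onto $A$.
\end{lemm}

\begin{proof}
Let $\bar a(y)$ be the class of $a_y$ in the torsion-free group $\QQ^\times/\La^\times$. Call $(y,y')$ \emph{good} if the coefficient of $[yy']$ in $[y][y']$ is a unit. In that case $a_ya_{y'}\in\La a_{yy'}$. The pair $(y'^{-1},y^{-1})$ is then also good, which gives the opposite divisibility. So $\bar a(yy')=\bar a(y)\bar a(y')$ for good pairs.

The coefficient in question is the volume of $K^1_\ft\cap(y^{-1}K^1_\ft y)(y'K^1_\ft y'^{-1})$, where $K^1_\ft$ has volume $1$. It equals $1$ if $y$ or $y'$ lies in $K_\ft$, if $y,y'$ lie in different factors, or if both are dominant. Let $\Pi_j$ be the element $\Pi$ of the $j$th factor. The pair $(\Pi_j^b,\Pi_j)$ is good as well. Indeed, $\Pi_j$ normalizes the standard Iwahori subgroup, in which $K_\ft^1$ is normal. So the set above is a subgroup of $K^1_\ft$, and its volume is a power of $p$.

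Thus $\bar a$ is a homomorphism on the finite group $K_\ft/K^1_\ft$, so is trivial there, and $\bar a$ is bi-invariant under $K_\ft$. Let $\nu_j:B^\times_\ft\to\ZZ$ be minus the valuation of the reduced norm on the $j$th factor, so that $\nu_j(\Pi_j)=1$. Put $\chi=\prod_ja_{\Pi_j}^{\nu_j}$. Then $\bar a$ agrees with $\chi$ modulo units on the $\Pi_j^b$, hence on the dominant elements with exponents $(1^b,0,\dots,0)$, hence on all dominant elements. By the Cartan decomposition they agree everywhere.
\end{proof}

Since finite $p$-groups are monomial, $\eta_\ft$ is induced from a character of an open subgroup $U_\ft$ of $J^1_\ft$. Let $e_\ft\in\Hh_\La(G)$ be the idempotent of this character, and put $J_\ft=K_\ft J_\ft^1$.

\begin{prop}\label{prop:red}
The category $\Rr_\La(G)$ is a product, over all $\ft$, of subcategories with progenerators $\Hh_\La(G)e_\ft$. There is an isomorphism $\Theta_\ft:H_\ft\to e_\ft\Hh_\La(G)e_\ft$ which takes $\La[K_\ft/K^1_\ft]$ into $\Hh_\La(J_\ft)$.
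\end{prop}

\begin{proof}
The representations $\Hh_\La(G)e_\ft$ are finitely generated and projective. For $\ft\ne\ft'$, the module $e_\ft\Hh_\La(G)e_{\ft'}$ is torsion-free, and it vanishes over $\QQ$ by Theorem~\ref{thm:Chinello}(i); so it is zero. Every non-zero smooth representation has a simple subquotient $V$. Each element of $\La$ acts on $V$ by zero or invertibly, so $V$ is an irreducible representation over $\QQ$ or over some $\Fb_\ell$. By Theorem~\ref{thm:Chinello}(i) again, $e_\ft V\ne0$ for some $\ft$. This proves the first assertion.

Identify $\Hh(G,\eta_\ft)$ with $e_\ft\Hh_\QQ(G)e_\ft$. Each line in Theorem~\ref{thm:Chinello}(ii) contains exactly one of the basis elements $e_\ft ge_\ft$. Write this element as $a_y\Theta([y])$. The map $\Theta$ preserves $\tau$, so~\eqref{eq:pairing}, applied in both algebras, gives $a_ya_{y^{-1}}\in\La^\times$. Now apply Lemma~\ref{lem:rigid} and put $\Theta_\ft([y])=\chi(y)\Theta([y])$.
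\end{proof}

In particular, the level zero part of $\Rr_\La(G)$ is a direct factor, equivalent to the category of $H$-modules. The same follows for a product of such groups, by treating one factor at a time. This proves Theorem~\ref{thm:C} and, with Theorem~\ref{thm:compare}, Theorem~\ref{thm:B}.

\section{Blocks}\label{S.blocks}

From now on, $R$ is an integral domain and a $\Zb[1/p]$-algebra, and $S$ is the set of primes invertible in $R$. Thus $R$ is a $\La$-algebra.

\subsection{The unipotent case}
Let $G'=\prod_i\GL_{r_i}(D_i)$, and put $\Gf'=\prod_i\GL_{r_i}(k_{D_i})$ and $H'=\bigotimes_iH(r_i,D_i)$. Let $e'=\bigotimes_ie_{r_i\cdot1}$. By Lemma~\ref{lem:classes}, $e'$ is central, and $e'H'$ is Morita equivalent to $\bigotimes_i\Ss_\La(r_i,D_i)$. The modules over $e'H'\otimes R$ form a direct factor of $\Rr_R(G')$ which contains the trivial character. The following result shows that this factor is the principal block.

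\begin{prop}[cf.~\cite{SS16,HKSS}]\label{prop:principal}
The only central idempotents of $e'H'\otimes R$ are $0$ and $e'$.
\end{prop}

\begin{proof}
Let $z$ be a central idempotent. For a representation $M$ of $\Gf'$ with $e'M=M$, let $V(M)$ be the compact induction to $G'$ of its inflation. The functor $V$ is exact and commutes with change of coefficients. It suffices to show that $z$ or $e'-z$ kills the progenerator $V(e'R[\Gf'])$.

Suppose first that $R$ is an algebraically closed field; here we follow~\cite{SS16}. Let $M_0$ be induced from the trivial character of a Borel subgroup. The endomorphism algebra of $V(M_0)$ is an Iwahori--Hecke algebra, whose centre is an integral domain. So we may assume that $z$ kills $V(M_0)$. Every simple $e'R[\Gf']$-module is a subquotient of $M_0$: this is clear in characteristic zero, and holds in characteristic $\ell$ because the unipotent characters form a basic set~\cite{GH}. By exactness, the idempotent $z$ kills $V(M)$ for every $M$ of finite length, as required. If $R$ is any domain of positive characteristic, we embed it in an algebraically closed field, which does not change $S$.

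Combined with Theorem~\ref{thm:compare}, this has the following consequence. Let $C$ be an algebraically closed field of characteristic different from $p$, and define contents using the set of primes invertible in $C$. Then each tuple of classes $(\fs_i)$ cuts out a single block of $\Rr_C(G')$.

Now let $R$ have characteristic zero. For each irreducible $\QQ$-representation $\pi$ of $\Gf'$ with $e'\pi=\pi$, choose a stable $\La$-lattice $M_\pi$. Take $C$ to be an algebraic closure of the fraction field of $R$. We see that $z$ acts on the free $R$-module $V(M_\pi\otimes R)$ by a scalar $z(\pi)\in\{0,1\}$, which depends only on the label of $\pi$. For $\ell\notin S$, there is a homomorphism from $R$ to an algebraically closed field $C$ of characteristic $\ell$. If the labels of $\pi,\pi'$ have the same prime-to-$\ell$ part, then the non-zero representations $V(M_\pi\otimes C)$ and $V(M_{\pi'}\otimes C)$ lie in the same block. So $z(\pi)=z(\pi')$.

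The labels which occur lie in $X^S$. Removing their $\ell$-parts one prime at a time, we reach the trivial label. So $z(\pi)$ is constant, and we may assume it is $0$. Then $z$ kills $V(e'R[\Gf'])$ after extending scalars to the fraction field, hence kills it.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of the Main Theorem]
By Proposition~\ref{prop:red}, $\Rr_R(G)$ is the product of the categories of modules over the algebras $H_\ft\otimes R$. Apply Lemma~\ref{lem:classes} to each tensor factor of $H_\ft$. This decomposes $\Rr_R(G)$ further, into factors $\mathfrak B$ indexed by $\ft$ and a tuple of classes $(\fs_j)$.

Fix such a factor, and let $\g$ run through the tensor products of the idempotents $\g_\bl$ attached to the $\fs_j$. Put
$$
J=J_\ft,\qquad\varrho=\bigoplus_\g\Hh_\La(J)\,\Theta_\ft(\g)\otimes_\La R.
$$
Each $\Hh_\La(J)\Theta_\ft(\g)$ is a direct summand of $\Hh_\La(J)e_\ft$, so is free of finite rank over $\La$. We have $\cInd_J^G\varrho=\bigoplus_\g\Hh_R(G)\Theta_\ft(\g)$, which is a progenerator of $\mathfrak B$ by Lemma~\ref{lem:classes}. By Proposition~\ref{prop:red} and Theorem~\ref{thm:compare},
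$$
\Hh(G,\varrho)\cong\bigoplus_{\g,\g'}\g'H_\ft\g\otimes R\cong\bigotimes_i\Ss_R(r_i,D_i),
$$
where the pairs $(r_i,D_i)$ are all those attached to the classes $\fs_j$ in paragraph~\ref{SS.classes}. By Proposition~\ref{prop:principal}, the category of modules over this algebra is equivalent to the principal block of $\Rr_R\big(\prod_i\GL_{r_i}(D_i)\big)$. In particular, $\mathfrak B$ is indecomposable, so the factors $\mathfrak B$ are exactly the blocks of $\Rr_R(G)$.
\end{proof}

\begin{rema}\label{rem:division}
In contrast with the complex case, the $D_i$ cannot always be replaced by fields. Let $D$ be a quaternion algebra, $\ell$ an odd prime dividing $|k_F|+1$, and $R=\Zb_\ell$. The principal block of $D^\times$ is the category of modules over $A=R[\mu\rtimes\ZZ]$, where $\mu$ is the Sylow $\ell$-subgroup of $k_D^\times$ and $1\in\ZZ$ acts by inversion. Suppose it were equivalent to the principal block of $\prod_i\GL_{r_i}(F_i)$, for fields $F_i$. Comparing the Krull dimensions of the centres over $\QQ_\ell$ gives $\sum_ir_i=1$. Then $A$ would be the endomorphism ring of a finitely generated projective module over a connected commutative ring, so all its finite-dimensional simple $\QQ_\ell$-modules would have the same dimension. But the dimensions $1$ and $2$ both occur.
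\end{rema}

\begin{thebibliography}{99}

\bibitem{BR} C.~Bonnaf\'e and R.~Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. IH\'ES \textbf{97} (2003).

\bibitem{BM} M.~Brou\'e and J.~Michel, \emph{Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini}, J. reine angew. Math. \textbf{395} (1989).

\bibitem{BDK} J.~Brundan, R.~Dipper and A.~Kleshchev, \emph{Quantum linear groups and representations of $\GL_n(\mathbb F_q)$}, Mem. Amer. Math. Soc. \textbf{149} (2001).

\bibitem{BK} C.~J. Bushnell and P.~C. Kutzko, \emph{Semisimple types in $\GL_n$}, Compositio Math. \textbf{119} (1999).

\bibitem{Ch} G.~Chinello, \emph{Blocks of the category of smooth $\ell$-modular representations of $\GL(n,F)$ and its inner forms: reduction to level $0$}, Algebra Number Theory \textbf{12} (2018). Numbering as in arXiv:1705.05261.

\bibitem{Da1} J.-F. Dat, \emph{A functoriality principle for blocks of $p$-adic linear groups}, Contemp. Math. \textbf{691} (2017).

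\bibitem{Da2} J.-F. Dat, \emph{Equivalences of tame blocks for $p$-adic linear groups}, Math. Ann. \textbf{371} (2018).

\bibitem{DF} J.-F. Dat and J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\Zb[1/p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.

\bibitem{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976).

\bibitem{DS} B.~Drevon and V.~S\'echerre, \emph{D\'ecomposition en blocs de la cat\'egorie des repr\'esentations $\ell$-modulaires lisses de longueur finie de $\GL_m(D)$}, Ann. Inst. Fourier \textbf{73} (2023). Numbering as in arXiv:2102.05898.

\bibitem{GH} M.~Geck and G.~Hiss, \emph{Basic sets of Brauer characters of finite groups of Lie type}, J. reine angew. Math. \textbf{418} (1991).

\bibitem{GSZ} M.~Grabitz, A.~J. Silberger and E.-W. Zink, \emph{Level zero types and Hecke algebras for local central simple algebras}, J. Number Theory \textbf{91} (2001).

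\bibitem{Gr} J.~A. Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. \textbf{80} (1955).

\bibitem{He} D.~Helm, \emph{The Bernstein center of the category of smooth $W(k)[\GL_n(F)]$-modules}, Forum Math. Sigma \textbf{4} (2016).

\bibitem{HKSS} D.~Helm, R.~Kurinczuk, D.~Skodlerack and S.~Stevens, \emph{Block decompositions for $p$-adic classical groups and their inner forms}, arXiv:2405.13713.

\bibitem{HL} R.~B. Howlett and G.~I. Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra \textbf{165} (1994).

\bibitem{JS} A.~Joyal and R.~Street, \emph{The category of representations of the general linear groups over a finite field}, J. Algebra \textbf{176} (1995).

\bibitem{Lu} G.~Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem{MS} A.~M\'inguez and V.~S\'echerre, \emph{Types modulo $\ell$ pour les formes int\'erieures de $\GL_n$ sur un corps local non archim\'edien}, Proc. London Math. Soc. \textbf{109} (2014).

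\bibitem{Mo} L.~Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. \textbf{114} (1993).

\bibitem{SS6} V.~S\'echerre and S.~Stevens, \emph{Smooth representations of $\GL_m(D)$, VI: semisimple types}, Int. Math. Res. Not. (2012); arXiv:1009.1062.

\bibitem{SS16} V.~S\'echerre and S.~Stevens, \emph{Block decomposition of the category of $\ell$-modular smooth representations of $\GL_n(F)$ and its inner forms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem{Vi1} M.-F. Vign\'eras, \emph{Repr\'esentations $\ell$-modulaires d'un groupe r\'eductif $p$-adique avec $\ell\ne p$}, Progr. Math. \textbf{137}, Birkh\"auser, 1996.

\bibitem{Vi2} M.-F. Vign\'eras, \emph{Schur algebras of reductive $p$-adic groups, I}, Duke Math. J. \textbf{116} (2003).

\end{thebibliography}

\end{document}
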